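\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}[Definition]{Remark}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\ex}{\mathsf e}
\newcommand{\dd}{\mathsf d}
\newcommand{\mm}{\mathsf m}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{Effective almost-splitting of spacetimes under timelike Ricci curvature and tidal bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

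\begin{abstract}
We prove an almost-splitting theorem with a power rate, in the unmeasured Lorentzian Gromov--Hausdorff distance, for globally hyperbolic spacetimes of almost nonnegative timelike Ricci curvature which contain a long, almost maximizing timelike curve. Sectional curvature enters only through the tidal stretching along maximizers to the ends of the curve. This quantity is always finite and may grow like a negative power of the other errors. The Schwarzschild geometry shows that no more than a power can be allowed. Under almost nonnegative timelike sectional curvature we obtain the optimal rate, show that timelike geodesic completeness can replace global hyperbolicity, and show that the factor is close to an Alexandrov space of nonnegative curvature. These results strengthen a recent theorem of Gigli--Graf--McCann--Ohanyan--Woolgar--Zanardini and address two questions from their work.
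\end{abstract}

\tableofcontents

\section{Introduction}

A globally hyperbolic or timelike geodesically complete spacetime which obeys the strong energy condition can contain a complete timelike line only if it is a product. This is the Lorentzian splitting theorem. Its first version, due to Beem--Ehrlich--Markvorsen--Galloway \cite{BEMG}, assumed global hyperbolicity and a sign on the timelike sectional curvature. Ricci curvature was treated by Eschenburg \cite{Esch}, Galloway \cite{Gal} and Newman \cite{New}; see also Galloway--Horta \cite{GH}. More recently, Beran--Ohanyan--Rott--Solis \cite{BORS} carried the sectional version over to Lorentzian length spaces, and Braun--Gigli--McCann--Ohanyan--S\"amann \cite{BGMOS} found an elliptic proof of the Ricci version.

The Riemannian splitting theorem is stable, by the work of Cheeger--Colding \cite{CC}. The first Lorentzian statement of this kind is the following. We abbreviate
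\[
J_R:=J^{\cM}(\Upsilon_{-R},\Upsilon_R),\qquad J_R^X:=J^{\R\times X}((-R,x_0),(R,x_0)).
\]

\begin{Theorem}[Gigli--Graf--McCann--Ohanyan--Woolgar--Zanardini \cite{G6}]\label{T:old}
Let $(\cM,\mathsf g)$ be globally hyperbolic with timelike sectional curvature at least $-\delta\le0$, and let $\Upsilon:[-L,L]\to\cM$ be a unit speed timelike maximizer. Then $\dd_{LGH}(J_R,J_R^X)\le\Psi(\delta,L\,|\,R)$ for some pointed metric space $X$, where $\Psi\to0$ as $(\delta,L^{-1})\to0$ with $R$ fixed.
\end{Theorem}

The same paper shows that this conclusion fails for Schwarzschild exteriors of small mass, although they are Ricci-flat. Its outlook raises two problems: to allow $\Upsilon$ to be only almost maximizing, and to find an additional assumption (or a measured distance) under which a Ricci version holds. We solve the first problem, and we solve the second without changing the distance.

Let $\Upsilon:[-L,L]\to\cM$ be any piecewise smooth future timelike curve parametrized by proper time, with endpoints $p=\Upsilon_{-L}$, $q=\Upsilon_L$ and centre $o=\Upsilon_0$. Given $R>0$ and $\delta\ge0$, we define its \emph{deficit} $E$ and the total error $\eta$ by
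\begin{equation}\label{eta}
E:=\ell(p,q)-2L\ge0,\qquad \eta:=\frac RL+R\sqrt\delta+\sqrt{\frac ER}.
\end{equation}
On $I(p,q)$ put $F:=\ell(p,\cdot)$ and $G:=\ell(\cdot,q)$, and let $\ex:=\ell(p,q)-F-G\ge0$ be the \emph{excess}. A \emph{radial vector} at $z$ is the final velocity $V$ of a unit speed maximizer from $p$ to $z$, or the initial velocity $W$ of one from $z$ to $q$. The \emph{tidal constant} $\Lambda$ is the least nonnegative number such that
\[
\sec(\Pi)\ge-\Lambda\quad\text{for each plane $\Pi$ containing a radial vector at a point of }\{F,G\ge L/4,\ \ex\le R\}.
\]
In a globally hyperbolic spacetime these vectors form a compact set, so $\Lambda<\infty$.

\begin{Theorem}[Effective almost-splitting under timelike Ricci bounds]\label{T:main}
For each $n\ge2$ there are $C,c>0$ with the following property. Let $(\cM,\mathsf g)$ be a globally hyperbolic spacetime of dimension $n$ with $\Ric(v,v)\ge-\delta\,\mathsf g(v,v)$ for all timelike $v$, and let $\Upsilon$ be as above with $\eta\le1$. Then there is a complete pointed Riemannian manifold $X$ of dimension $n-1$ such that
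\begin{equation}\label{main}
\dd_{LGH}(J_R,J_R^X)\le C R\,(1+R\sqrt\Lambda)\,\eta^{c}.
\end{equation}
\end{Theorem}

In Theorem \ref{T:old} one has $\Lambda\le\delta\to0$. Here $\Lambda$ may tend to infinity, and no sectional bound is imposed on other planes, so the estimate applies to vacuum spacetimes. The factor $1+R\sqrt\Lambda$ cannot be replaced by one growing more slowly than every power of $\Lambda$, whatever $C$ and $c$ are (Appendix \ref{A:tidal}). Under the curvature hypothesis of Theorem \ref{T:old} we can say more.

\begin{Theorem}[The case of timelike sectional curvature bounds]\label{T:sec}
Let $(\cM,\mathsf g)$ have timelike sectional curvature at least $-\delta$, and let $\eta\le1$. Assume that $\cM$ is either globally hyperbolic or future timelike geodesically complete. In the second case no causality condition is imposed.
\begin{enumerate}
\item[(i)] There is a complete Riemannian $(n-1)$-manifold $X$ with $\dd_{LGH}(J_R,J_R^X)\le CR\sqrt\eta$, where $C$ is a numerical constant.
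\item[(ii)] There is a proper Alexandrov space $X$ of nonnegative curvature and dimension at most $n-1$ with $\dd_{LGH}(J_R,J_R^X)\le R\,\Psi_n(\eta)$, where $\Psi_n(\eta)\to0$ as $\eta\to0$.
\end{enumerate}
\end{Theorem}

The rate in (i) is optimal in each of the three terms of $\eta$ (Appendix \ref{A:rate}).

\begin{Remark}[On the factors]
The metric on the factor in \cite{G6} includes an additive constant, and its authors expect it to induce the discrete topology. Whenever the estimates of Theorems \ref{T:main} and \ref{T:sec}(i) are nontrivial, the relevant ball in our factor is a piece of a smooth spacelike hypersurface of $\cM$ with its induced metric.
\end{Remark}

We take from \cite{G6} the plan of comparing the flows of $F$ and $G$ and of using a level set as the factor. We smooth both functions first, in the manner of Greene--Wu \cite{GW}, and so need no theory of nonsmooth gradient flows. Under a Ricci bound we reverse the Riemannian order of argument, which begins with the excess estimate of Abresch--Gromoll \cite{AG}. We first show that the set where the excess is very small is almost a product, however small that set may be. This step uses the segment inequality of \cite{CC} and an integrated Riccati inequality as in Colding--Naber \cite{CN}. The product structure yields doubling and Poincar\'e inequalities whose constants no longer involve $\Lambda$. A weak Harnack inequality then shows that the set contains the whole diamond. This last step is a quantitative form of the maximum principle in \cite{BGMOS}.

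Section \ref{S:prelim} collects the known results we use. Section \ref{S:main} proves Theorem \ref{T:main}, and Section \ref{S:sec} proves Theorem \ref{T:sec}. Section \ref{S:outlook} lists what remains open, and the appendix contains the examples.

\subsection{Notation \& conventions}

Signs are as in \cite{G6}. The metric $\mathsf g=\langle\cdot,\cdot\rangle$ is smooth with signature $(+,-,\dots,-)$, and $|w|:=|\langle w,w\rangle|^{1/2}$. For orthonormal $v,w$ with $v$ timelike, $\sec(v\wedge w)=-\langle\Riem(w,v)v,w\rangle$. For a unit timelike $V$ we write $h_V(w):=\langle V,w\rangle^2-\langle w,w\rangle\ge0$. The time separation $\ell$ equals $-\infty$ on pairs which are not causally related, and $\tau:=\max(\ell,0)$. The volume measure is $\mm$, and $\Box:=\dv\nabla$. For a ball $B$, $aB$ is the concentric ball with $a$ times the radius.

The positive constants $C,c$ may change from line to line. They are numerical in Subsections \ref{S:angle}, \ref{S:charts} and \ref{S:rate}. In the rest of Sections \ref{S:prelim} and \ref{S:main} they depend only on $n$ unless we say otherwise.

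\section{Preliminary material}\label{S:prelim}

\subsection{Products and the Lorentzian Gromov--Hausdorff distance}

Put $\lambda(u,d):=\sqrt{u^2-d^2}$ if $u\ge d$ and $\lambda(u,d):=-\infty$ otherwise. The product $\R\times X$ over a metric space $(X,\dd)$ has time separation $\lambda(t-s,\dd(x,y))$. The function $\lambda$ is superadditive, and $\max(\lambda,0)^2$ is Lipschitz on bounded sets. Following Minguzzi--Suhr \cite{MS}, $\dd_{LGH}(Y,Y')$ is the infimum, over all correspondences $\mathcal R\subseteq Y\times Y'$, of
\[
\sup\{|\tau(x,y)-\tau(x',y')|:(x,x'),(y,y')\in\mathcal R\}.
\]

\subsection{Comparison estimates}

Each statement below has a time dual, which we also use.

\begin{Lemma}[Support functions]\label{L:support}
In any spacetime, let $\sigma:[0,l]\to\cM$ be a unit speed timelike maximizer with final velocity $V$. Suppose that $\sec\ge-k^2$, $k>0$, on the planes containing $\dot\sigma_s$ for $l-b\le s\le l$. Then near $\sigma_l$ there is a smooth $v\le\ell(\sigma_0,\cdot)$ such that, at $\sigma_l$,
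\[
v=l,\qquad\nabla v=V,\qquad\Hess v\ge-k\coth(kb)\,h_V .
\]
\end{Lemma}

\begin{proof}
Write a small vector at $\sigma_l$ as $w=aV+w^\perp$, and let $P_s$ be parallel transport to $\sigma_{l-b+s}$. Define $v(\exp w)$ as $l-b$ plus the length of
\[
[0,b]\ni s\mapsto\exp P_s\Big(\frac sb\,aV+\frac{\sinh ks}{\sinh kb}\,w^\perp\Big).
\]
The claim follows from the first and second variation formulas.
\end{proof}

If $b=l$, then along any unit speed timelike geodesic through $\sigma_l$ we get, at that point,
\begin{equation}\label{cosh}
(\cosh kv)''\ge k^2\cosh kv .
\end{equation}

Now let $\cM$ be globally hyperbolic. Then $\tau$ is continuous and maximizers exist. On $\{\ell>0\}$ the function $\ell$ is locally semiconvex, and it is smooth off the cut locus, which is a relatively closed null set \cite{BEE,McC}. Thus almost every pair $x\ll y$ is joined by a unique affinely parametrized maximizer $\sigma_{xy}:[0,1]\to\cM$. By semiconvexity, lower Hessian bounds obtained from support functions also hold distributionally.

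Assume in addition that $\Ric(v,v)\ge-\delta\,\mathsf g(v,v)$ for timelike $v$. Then
\begin{equation}\label{box}
\Box F\le\frac{n-1}F+\sqrt{(n-1)\delta}\qquad\text{distributionally on }I^+(p),
\end{equation}
see \cite{Oct,Braun,BGMOS}. By Bishop's comparison \cite{EJK}, off the cut locus and for $\sqrt\delta\,\ell(x,y)\le1$,
\begin{equation}\label{jac}
y\mapsto\sigma_{xy}(s)\ \text{ is injective with Jacobian at least }cs^n\qquad(0<s\le1).
\end{equation}
Use \eqref{jac} for $s\ge1/2$ and its time dual for $s\le1/2$. If $\sqrt\delta\,\tau\le1$ on $B\times B'$ and $\varphi\ge0$, this gives the segment inequality
\begin{equation}\label{segment}
\iint_{\{x\ll y\}\cap(B\times B')}\int_0^1\varphi(\sigma_{xy}(s))\,ds\,d\mm\,d\mm\le C\big(\mm(B)+\mm(B')\big)\int_{J^+(B)\cap J^-(B')}\varphi\,d\mm .
\end{equation}

\subsection{The weak Harnack inequality}

Consider the following conditions on a Riemannian ball $B$ of radius $r$, where $\varphi$ is any Lipschitz function:
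\begin{equation}\label{PI}
\mm(B)\le C_0\,\mm(\tfrac12B),\qquad\inf_{a\in\R}\int_B|\varphi-a|\,d\mm\le C_0\,r\int_{C_0B}\|d\varphi\|\,d\mm .
\end{equation}
They imply a local Sobolev inequality, and Moser's iteration then gives the following standard result; see \cite{HK,SC,BB}.

\begin{Theorem}[Weak Harnack inequality]\label{T:harnack}
There are $C,\beta>0$ depending only on $C_0$ with the following property. Suppose that every ball $B$ with centre in $B(z,Cr)$ and radius at most $Cr$ satisfies \eqref{PI}, with $C_0B$ relatively compact. Let $\mathcal L$ be a divergence form operator whose symmetric measurable coefficients lie between $1/2$ and $2$ times the metric. If $v>0$ is locally Lipschitz and $\mathcal Lv\le0$ weakly on $B(z,Cr)$, then
\[
\Big(\frac1{\mm(B(z,r))}\int_{B(z,r)}v^\beta\,d\mm\Big)^{1/\beta}\le C\inf_{B(z,r)}v .
\]
\end{Theorem}

\section{The effective almost-splitting theorem}\label{S:main}

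Throughout this section $\cM$ is globally hyperbolic and, by scaling, $R=1$. The first two subsections use no Ricci bound and will also serve for Theorem \ref{T:sec}.

\subsection{Angle estimate and smoothing}\label{S:angle}

Fix $k\ge1/L$ and $0<\omega\le\omega_0$, where $\omega_0$ is a small numerical constant. We assume that
\begin{equation}\label{radial}
\sec\ge-k^2\ \text{ on planes containing a radial vector at a point of }\{F,G\ge L/4,\ k\ex\le2\omega^2\},
\end{equation}
and we set
\[
\Omega:=\{F,G>L/2,\ k\ex<\omega^2\}\ \Subset\ \Omega':=\{F,G>L/3,\ k\ex<2\omega^2\}.
\]

\begin{Lemma}[Angle estimate]\label{L:angle}
Let $V,W$ be incoming and outgoing radial vectors at $z\in\Omega'$. In the sense of lower supports, $\Hess F\ge-Ckh_V$ and $\Hess G\ge-Ckh_W$ at $z$. The hyperbolic angle $\alpha$ between $V$ and $W$ is at most $C\sqrt{k\ex(z)}$.
\end{Lemma}

\begin{proof}
The excess does not increase as one moves along a maximizer towards $p$ or towards $q$. Hence Lemma \ref{L:support} applies with $b=L/12$. It gives $\Hess F\ge-13kh_V$ wherever $F\ge L/3$, $G\ge L/4$ and $k\ex\le2\omega^2$. The bound for $G$ is dual.

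Let $\sigma$ be the maximizer with initial velocity $W$, restricted to $[0,1/(12k)]$, and put $y:=(F\circ\sigma)'\ge1$. Then $y(0+)\ge\cosh\alpha$ and $y'\ge-13k(y^2-1)$. Therefore
\[
\frac{y-1}{y+1}\ge\tanh^2(\alpha/2)\exp(-26ks).
\]
Since $\int(y-1)\,ds\le\ex(z)$, we obtain $\tanh^2(\alpha/2)\le Ck\ex(z)$. As $\omega_0$ is small, the claim follows.
\end{proof}

\begin{Lemma}[Smoothing]\label{L:smooth}
There are smooth functions $f,\tilde f$ on $\Omega$ with future timelike gradients such that $|f-F|+|\tilde f+G|\le\omega$ and the following holds. Put $T:=\nabla f/|\nabla f|$ and $\|w\|^2:=2\langle T,w\rangle^2-\langle w,w\rangle$. At each point, any two among $\nabla f$, $\nabla\tilde f$ and the radial vectors differ by at most $C\omega$ in this norm, and
\begin{equation}\label{hess}
\Hess f\ge-Ck\|\cdot\|^2,\qquad\Hess\tilde f\le Ck\|\cdot\|^2 .
\end{equation}
\end{Lemma}

\begin{proof}
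Choose finitely many compactly supported vector fields which span the tangent spaces over $\overline\Omega$. Let $\psi_a$ be the composition of their flows for times $a=(a_1,a_2,\dots)$. Define $f:=\int F\circ\psi_a\,\chi_\varepsilon(a)\,da$, where $\chi_\varepsilon$ is a mollifier of width $\varepsilon$, and define $\tilde f$ in the same way from $-G$. These functions are smooth because $a\mapsto\psi_a(z)$ is a submersion near $0$, and they converge uniformly as $\varepsilon\to0$.

Suppose that $\varepsilon_j\to0$ and $z_j\to z\in\overline\Omega$. The gradients of the smoothings at $z_j$, and the radial vectors at points tending to $z$, accumulate only in the convex hull of the radial vectors at $z$. By Lemma \ref{L:angle}, the latter make angles at most $C\omega$ with each other. This proves the first order statement for small $\varepsilon$. Finally,
\[
\Hess(F\circ\psi_a)=\psi_a^*\Hess F+dF(\nabla d\psi_a),
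\]
and the last term is $O(|a|)$. So \eqref{hess} follows from Lemma \ref{L:angle} in the same way.
\end{proof}

From now on, balls in $\Omega$ refer to the distance $\rho$ of the Riemannian metric $\|\cdot\|^2$. Its volume measure is $\mm$. The functions $F,G,f$ are $2$-Lipschitz. Since $\nabla\ex=W-V$ almost everywhere,
\begin{equation}\label{lip}
\ex\text{ is $C\omega$-Lipschitz and }\sqrt{k\ex}\text{ is $Ck$-Lipschitz.}
\end{equation}

We say that a statement holds for \emph{deep} balls if there is a constant $K$ such that it holds for each ball $B$ with $KB\Subset\Omega$. Future causal vectors satisfy $\|w\|\le2\langle V,w\rangle$ and $\|w\|\le2\,df(w)$. As $F$ increases along causal curves of $\cM$, a causal curve between two points of a deep ball $B$ stays in $9B$. Its $\rho$-length is at most twice the increment of $f$. The other curves constructed below also have $\rho$-length at most a constant times the radius under consideration, so they stay in $\Omega$.

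\subsection{Flow charts and comparison of diamonds}\label{S:charts}

Let $\Phi$ and $\tilde\Phi$ be the flows of $Z:=\nabla f/|\nabla f|^2$ and $\tilde Z:=\nabla\tilde f/|\nabla\tilde f|^2$. A vector $w$ tangent to a level set of $f$ and carried by $\Phi$ stays tangent to the level sets, and $\frac d{ds}|w|^2=-2\Hess f(w,w)/|\nabla f|^2$. The same holds for $\tilde f$. By \eqref{hess}, for $s\ge0$,
\begin{equation}\label{contract}
|d\Phi_sw|\le\exp(Cks)|w|\quad(w\perp Z),\qquad|d\tilde\Phi_{-s}w|\le\exp(Cks)|w|\quad(w\perp\tilde Z).
\end{equation}
In particular $\|d\Phi_s\|\le2$ and $\|d\tilde\Phi_{-s}\|\le2$ for $0\le s\le c/k$.

Let $S$ be a level set of $f$, let $\dd$ be the intrinsic distance of $-\mathsf g|_S$, and let $\pi$ be the projection to $S$ along $Z$.

\begin{Definition}[Accuracy]
The level set $S$ is \emph{$\zeta$-accurate} on a ball $B$ if
\begin{equation}\label{accurate}
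\lambda(t-s-\zeta,\dd(x,y))\le\ell(\Phi_sx,\Phi_ty)\le\lambda(t-s+\zeta,\dd(x,y))
\end{equation}
whenever $x,y\in S$, $s,t\ge0$ and $\Phi_sx,\Phi_ty\in B$.
\end{Definition}

\begin{Proposition}[Almost Pythagoras formula for short times]\label{P:short}
Let $B$ be a deep ball of radius $r\le1/k$. Every level set of $f$ which meets $B$ is $C(\omega+kr)r$-accurate on $B$.
\end{Proposition}

\begin{proof}
Put $\theta:=\omega+kr$, $\Delta:=t-s\le4r$, $d:=\dd(x,y)$ and $\zeta:=C_1\theta r$, with $C_1$ large.

For the lower bound we may assume $\Delta\ge d+\zeta$. Let $\beta:[0,1]\to S$ be a constant speed shortest path from $x$ to $y$. By \eqref{contract}, the curve $\gamma_u:=\Phi_{s+u\Delta}(\beta_u)$ satisfies
\[
\langle\dot\gamma,\dot\gamma\rangle\ge\Delta^2-d^2-C\theta\Delta^2\ge(\Delta-\zeta)^2-d^2 .
\]
This proves the lower bound.

For the upper bound, let $\tilde\pi$ be the projection to $S$ along $\tilde Z$, and let $w^\perp$ be the part of $w$ orthogonal to $\tilde Z$. At points above $S$, the vector $d\tilde\pi(w)$ is the orthogonal sum of $d\tilde\Phi_{-u}w^\perp$, with $0\le u\le Cr$, and a multiple of the timelike vector $\tilde Z$. Hence $|d\tilde\pi(w)|\le\exp(Ckr)|w^\perp|$. Since $|Z^\perp|\le C\omega$, projecting an orbit of $Z$ gives $\dd(\pi z,\tilde\pi z)\le C\omega r$. Thus any curve $\gamma$ from $\Phi_sx$ to $\Phi_ty$ which lies in $9B$ and above $S$ satisfies
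\begin{equation}\label{project}
d\le\exp(Ckr)\int|\dot\gamma^\perp|+C\omega r .
\end{equation}
If $\gamma$ is causal, then $(|\dot\gamma|^2+|\dot\gamma^\perp|^2)^{1/2}=d\tilde f(\dot\gamma)/|\nabla\tilde f|\le(1+C\omega)\,df(\dot\gamma)$. Integrating along a maximizer and using \eqref{project}, we find $(\ell^2+d^2)^{1/2}\le\Delta+C\theta r$.
\end{proof}

\begin{Proposition}[From charts to diamonds]\label{P:diamond}
Suppose that $E\le1/4$, that $B(o,20)$ is deep, and that $S=\{f=f(o)-2\}$ is $\zeta$-accurate on it with $\zeta\le1$. Write $o=\Phi_2x_0$ and $\Upsilon_{\pm1}=\Phi_{t_\pm}x_\pm$ with $x_0,x_\pm\in S$. Then
\begin{equation}\label{tips}
|t_\pm-(2\pm1)|\le E+2\omega,\qquad\dd(x_0,x_\pm)\le C\sqrt{E+\omega+\zeta}.
\end{equation}
Moreover, if $|t_\pm-(2\pm1)|+\dd(x_0,x_\pm)\le\xi\le1-\zeta$, then $\dd_{LGH}(J_1,J_1^X)\le C\sqrt{\zeta+\xi}$ for a complete Riemannian $(n-1)$-manifold $X$.
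\end{Proposition}

\begin{proof}
The reverse triangle inequality gives $L+s\le F(\Upsilon_s)\le L+s+E$. This shows that $J_1\subseteq B(o,10)$ and proves the first estimate. The second follows from \eqref{accurate}, because the time separation between $o$ and either tip is at least $1$.

The closed $\dd$-ball of radius $10$ about $x_0$ is compact. Let $X$ be the component of $S$ containing it, made complete by a conformal factor which is at least $1$ and equals $1$ on that ball. The ball of radius $2$ and the distances in it are unchanged.

Let $Q_u$ be the closed ball of radius $u$ about $(2,x_0)$ for the geodesic metric $|t-s|+\dd(x,y)$ on $\R\times X$. Then $Q_1$ is a translate of $J_1^X$. Identify $(t,x)$ with $\Phi_tx$. Applying \eqref{accurate} to pairs which contain a tip gives
\[
Q_{1-\zeta-\xi}\subseteq J_1\subseteq Q_{1+\zeta+\xi}.
\]
So the pairs in $J_1\times Q_1$ at distance at most $\zeta+\xi$ form a correspondence. By \eqref{accurate} it distorts $\tau^2$ by at most $C(\zeta+\xi)$, and the claim follows.
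\end{proof}

\subsection{Hessian estimate and almost invariance under the flow}\label{S:ricci}

We now impose the Ricci bound of Theorem \ref{T:main} and set
\begin{equation}\label{parameters}
k:=\eta^{-1/N},\qquad\omega:=k^{-A},\qquad r_0:=k^{-2}.
\end{equation}
The exponents $3\le A\le N$ depend only on $n$. We choose $A$ in Proposition \ref{P:translate} and $N$ in Subsection \ref{S:proof}; the constants $C,c$ do not depend on them. We assume that $k$ is large and that $\Lambda\le k^2$. Then \eqref{radial} holds and $\eta\le\omega$. By \eqref{box}, $\Box F\le C\eta$ on $\{F>L/4\}$ and $\Box G\le C\eta$ on $\{G>L/4\}$.

\begin{Definition}[Regular balls]
A ball $B=B(z,r)$ is \emph{regular} if there is a ball $B'=B(z',r)$ with $\rho(z,z')\le Cr$ such that $x\ll y$ for all $x\in B$, $y\in B'$, and every affinely parametrized maximizer $\sigma:[0,1]\to\cM$ between such points has $\|\dot\sigma\|\le Cr$.
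\end{Definition}

\begin{Lemma}[Doubling and Poincar\'e inequality]\label{L:PI}
Deep regular balls satisfy \eqref{PI} with $C_0=C_0(n)$.
\end{Lemma}

\begin{proof}
Contracting $B$ along maximizers towards $z'$ by a small fixed factor maps it into $B'$. Contracting $B'$ towards $z$ maps it into $\frac12B$. By \eqref{jac}, $\mm(B)\le C\mm(B')\le C^2\mm(\frac12B)$. Moreover $|\varphi(x)-\varphi(y)|\le Cr\int_0^1\|d\varphi\|(\sigma_{xy}(s))\,ds$. Integrate this over $B\times B'$, apply \eqref{segment}, and take for $a$ the mean of $\varphi$ on $B'$.
\end{proof}

\begin{Lemma}[Small balls are regular]\label{L:small}
Along a causal geodesic in $\Omega$ on which $f$ increases by at most $1/k$, the quantities $(f\circ\sigma)'$ and $\|\dot\sigma\|$ vary by at most a factor $C$. Deep balls of radius $r\le c/k$ are regular.
\end{Lemma}

\begin{proof}
Put $y:=(f\circ\sigma)'$ and $\tilde y:=(\tilde f\circ\sigma)'$. The quantities $y$, $\tilde y$ and $\|\dot\sigma\|$ are comparable. By \eqref{hess}, $(\log y)'\ge-Cky$ and $(\log\tilde y)'\le Cky$. Integration proves the first claim.

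If $\gamma:[0,1]\to\Omega$ has $\|\dot\gamma\|<r$, then $u\mapsto\Phi_{5ru}(\gamma_u)$ is future timelike, since $\|d\Phi_{5ru}\|\le2$. Together with the time dual this shows that
\begin{equation}\label{push}
\rho(x,y)<r\quad\Longrightarrow\quad\tilde\Phi_{-5r}y\ll x\ll\Phi_{5r}y .
\end{equation}
Take $z':=\tilde\Phi_{5r}\Phi_{5r}z$. Then $x\ll\Phi_{5r}z\ll y$ for $x\in B$ and $y\in B'$. The speed bound follows from the first claim.
\end{proof}

Off the cut loci of $p$ and $q$, let $\mu\ge0$ be the least number with $\Hess F\ge-\mu h_V$ and $\Hess G\ge-\mu h_W$. Pointwise we know only that $\mu\le Ck$, but $\mu$ is small on average.

\begin{Lemma}[Hessian estimate]\label{L:mu}
On a deep ball $B$ of radius at least $r_0$ we have $\int_B\mu^3\,d\mm\le Ck^4\omega\,\mm(B)$.
\end{Lemma}

\begin{proof}
Parametrize the last unit of the maximizer from $p$ to $z$ by $s\in[-1,0]$. The symmetric operator $\mathcal S:=\nabla V$ on $(V^\perp,h_V)$ represents $-\Hess F$ and has trace $\Box F$. The Riccati equation gives $\mathcal S'\le k^2$ and $(\tr\mathcal S)'\le\delta-\tr\mathcal S^2$.

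Suppose that $\mathcal S(0)$ has an eigenvalue $a>0$. Then $a\le Ck$, and $\tr\mathcal S^2\ge a^2/4$ on an interval of length $a/(2k^2)\le1$. Hence $a^3/(8k^2)\le C\eta+(\Box F)_-(z)$, where the subscript denotes the negative part. With the dual estimate,
\[
\mu^3\le Ck^2\big(\eta+(\Box F)_-+(\Box G)_-\big).
\]
The distribution $(C\eta-\Box F)+(C\eta-\Box G)=2C\eta+\Box\ex$ is a nonnegative measure. Off the cut loci it dominates $(\Box F)_-+(\Box G)_-$. Test it with a $(1/r_0)$-Lipschitz cutoff which equals $1$ on $B$ and vanishes outside $2B$. By \eqref{lip}, its mass on $B$ is at most $C(\eta+\omega/r_0)\mm(2B)$. For radii up to $c/k$ the claim now follows from doubling (Lemmas \ref{L:PI} and \ref{L:small}). Larger balls are handled by covering them with balls of radius $r_0$; only radii comparable to $r_0$ are used below.
\end{proof}

\begin{Proposition}[Almost invariance of $\ell$]\label{P:translate}
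The exponent $A$ can be chosen so that the following holds. If $B(x,r_0)$ is deep, $y\in B(x,r_0)$, $x\le y$ and $|s|\le r_0$, then
\[
\ell(x,y)\le\ell(\Phi_sx,\Phi_{s+k^{-10}}y).
\]
\end{Proposition}

\begin{proof}
Put $B:=B(x,10r_0)$. For fixed $u\in[0,r_0]$, define on $B\times B$
\[
D(a,b):=\big|\tau(\Phi_{-u}a,\Phi_{-u}b)^2-\tau(a,b)^2\big| .
\]

\noindent\textbf{STEP 1: $D$ is small on average.} At a pair $a\ll b$ off the cut locus, the gradient of $\tau^2$ is $(-2\dot\sigma_0,2\dot\sigma_1)$, where $\sigma=\sigma_{ab}$. For $a,b\in4B$, Lemma \ref{L:small} gives $\|\dot\sigma\|\le Cr_0$. As $\tau^2$ is continuous and vanishes off $\{a\ll b\}$, it is locally $Cr_0$-Lipschitz on $4B\times4B$.

By \eqref{segment}, almost every $\sigma$ spends zero time in the cut loci of $p$ and $q$. The functions $F\circ\sigma$ and $G\circ\sigma$ are semiconvex, so each of their derivatives drops by at most $Cr_0^2\int_0^1\mu(\sigma)$ from $0$ to $1$. Both $(F\circ\sigma)'$ and $-(G\circ\sigma)'$ are within $C\omega$ of $\langle Z,\dot\sigma\rangle$. Hence the derivative of $\tau^2$ in the direction $(Z,Z)$ satisfies
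\[
2\big|\langle Z,\dot\sigma_1\rangle-\langle Z,\dot\sigma_0\rangle\big|\le C\omega+Cr_0^2\int_0^1\mu(\sigma).
\]
This derivative vanishes almost everywhere on $\{\tau=0\}$. By \eqref{segment}, Lemma \ref{L:mu}, H\"older's inequality and doubling, the integral of its absolute value over $2B\times2B$ is at most $C\omega^{1/3}\mm(B)^2$.

The function $|\nabla f|^2\dv Z$ is minus the trace of $\Hess f$ with respect to $\|\cdot\|^2$, so $\dv Z\le Ck$. The backward flow for times up to $r_0$ therefore pushes $\mm$ forward to at most $C\mm$. Integrating along it yields
\[
\iint_{B\times B}D\,d\mm\,d\mm\le C\omega^{1/3}\mm(B)^2 .
\]

\noindent\textbf{STEP 2: $D$ is small everywhere.} The curve $[0,u]\ni t\mapsto\tilde\Phi_{t-u}\Phi_{-t}a$ has speed at most $2\|Z-\tilde Z\|$. Thus $\Phi_{-u}$ is within $C\omega$ of the $2$-Lipschitz map $\tilde\Phi_{-u}$. Consequently $D$ changes by at most $C(\varepsilon+\omega)$ when $a,b\in\frac12B$ move by at most $\varepsilon r_0$, where $\varepsilon\le1$. By doubling, these small balls have volume at least $c\varepsilon^\nu\mm(B)$ for some $\nu=\nu(n)$. Step 1 gives
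\[
D\le C\big(\varepsilon+\omega+\varepsilon^{-2\nu}\omega^{1/3}\big)\qquad\text{on }\tfrac12B\times\tfrac12B .
\]
We take $\varepsilon:=k^{-23}$ and $A:=69(2\nu+1)$, so that $D\le k^{-22}$.

\noindent\textbf{STEP 3: Conclusion.} Put $y':=\Phi_{k^{-10}}y$, so that $\tau(x,y')\ge\ell(x,y)+\frac12k^{-10}$. Apply Step 2 with $u=|s|$ to the later of the pairs $(x,y')$ and $(\Phi_sx,\Phi_sy')$. It gives $\tau(\Phi_sx,\Phi_sy')\ge\tau(x,y')-k^{-11}>\ell(x,y)\ge0$.
\end{proof}

\subsection{Almost Pythagoras formula and regularity at large scales}

\begin{Proposition}[Almost Pythagoras formula for long times]\label{P:long}
Let $B$ be a deep ball of radius $r\in[r_0,200]$. Every level set $S$ of $f$ which meets $B$ is $Ck^{-3}$-accurate on $B$.
\end{Proposition}

\begin{proof}
Call a causally related pair $(a,b)$ \emph{short} if $f(b)-f(a)\le Ck^{-4}$. Iterating Proposition \ref{P:translate} at most $Ck^2$ times, we get for short pairs in $CB$ and $|u|\le Cr$
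\begin{equation}\label{iterate}
\ell(a,b)\le\ell(\Phi_ua,\Phi_{u+\zeta_1}b),\qquad\zeta_1:=Ck^{-8}.
\end{equation}
The iteration is legitimate: each intermediate pair is causally related with $f$-increment at most $Ck^{-4}$, so its points are less than $r_0$ apart. By Proposition \ref{P:short}, $S$ is $\zeta_2$-accurate on balls of radius $Ck^{-4}$ centred on it, with $\zeta_2:=Ck^{-7}$. Put $m:=\lceil k^4\rceil$ and $\zeta:=m(\zeta_1+\zeta_2)\le Ck^{-3}$.

For the upper bound in \eqref{accurate}, divide a maximizer from $\Phi_sx$ to $\Phi_ty$ at points $a_0,\dots,a_m$ with equal increments of $f$. Move each pair $(a_i,a_{i+1})$ down by \eqref{iterate} until its first point lies on $S$. This gives
\[
\ell(a_i,a_{i+1})\le\lambda\Big(\frac{t-s+\zeta}m,\ \dd(\pi a_i,\pi a_{i+1})\Big).
\]
Summing over $i$ proves the upper bound.

For the lower bound assume $t-s-\zeta\ge d:=\dd(x,y)$. Divide a shortest path in $S$ from $x$ to $y$ at equally spaced points $b_0,\dots,b_m$, and put $u:=(t-s-\zeta)/m$. Then $\ell(b_i,\Phi_{u+\zeta_2}b_{i+1})\ge\lambda(u,d/m)$. With $s_i:=s+i(t-s)/m$, inequality \eqref{iterate} gives $\ell(\Phi_{s_i}b_i,\Phi_{s_{i+1}}b_{i+1})\ge\lambda(u,d/m)$. The reverse triangle inequality finishes the proof.
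\end{proof}

The error $Ck^{-3}$ is much smaller than $r_0$, a scale at which Lemma \ref{L:small} applies. This is what removes $\Lambda$ from the constants.

\begin{Corollary}[Uniform regularity]\label{C:regular}
Deep balls of radius $r\le1$ are regular, with a constant independent of $k$.
\end{Corollary}

\begin{proof}
By Lemma \ref{L:small} we may assume $r\ge r_0$. Let $B=B(z,r)$, and take $z':=\Phi_{50r}z$. The level set through $\Phi_{-5r}z$ is $\zeta$-accurate on $200B$, with $\zeta\le Cr_0/k$. If $\rho(a,b)<r_0$, then \eqref{push} and \eqref{accurate} give $\dd(\pi a,\pi b)\le8r_0$. By subdividing paths, $\pi(B)$ and $\pi(B')$ lie within $16r$ of $\pi z$. For $x\in B$ and $y\in B'$, the increment $\Delta:=f(y)-f(x)$ lies in $[46r,54r]$. So \eqref{accurate} yields $r\le\ell(x,y)\le55r$.

Cut a maximizer $\sigma$ from $x$ to $y$ into three pieces with $f$-increments $\Delta_1,\Delta_2,\Delta_3$, where $\Delta_2=r_0$. Let $u_i\in\R^2$ have as its components the Lorentzian length of the $i$-th piece and the $\dd$-distance between the projections of its ends. In the Euclidean norm, \eqref{accurate} gives
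\[
|u_i|\le\Delta_i+\zeta,\qquad|u_1+u_2+u_3|\ge\Delta-\zeta .
\]
Let $\hat u$ be the unit vector in the direction of the sum. Its first component is at least $1/55$. We have $\hat u\cdot u_2\ge r_0-3\zeta$, and hence $|u_2-r_0\hat u|^2\le9r_0\zeta$. For large $k$ the middle piece therefore has length at least $cr_0$, and it occupies a parameter interval of length at least $cr_0/r$. Lemma \ref{L:small} gives $\|\dot\sigma\|\le Cr$ on it. Every point of $\sigma$ lies in such a piece.
\end{proof}

\subsection{Proof of the main result}\label{S:proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Both time separations are at most $3$, so $\dd_{LGH}\le3$ for every $X$. We will take $c=1/(2N)$. Then \eqref{main} is trivial if $\eta$ is bounded below or if $\sqrt\Lambda>k$. We may thus work in the setting of Subsection \ref{S:ricci}.

\noindent\textbf{STEP 1: An elliptic inequality for the excess.} At almost every point of $\Omega$, put $U:=(V+W)/|V+W|$ and $\mathcal Aw:=2\langle U,w\rangle U-w$. Since $U$ is close to $T$, the operator $\mathcal Lu:=\dv(\mathcal A\nabla u)$ satisfies the hypothesis of Theorem \ref{T:harnack} for the metric $\|\cdot\|^2$. The reflection $\mathcal A$ exchanges $V=\nabla F$ and $W=-\nabla G$. Hence
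\[
\mathcal LF=-\Box G\ge-C\eta,\qquad\mathcal LG=-\Box F\ge-C\eta,\qquad\mathcal L\ex\le C\eta .
\]
The function $\psi:=\exp(F-F(o))$ satisfies $\mathcal L\psi=\psi(\mathcal LF+\langle V,W\rangle)\ge\psi/2$.

Fix $K=K(n)$ so large that Propositions \ref{P:diamond} and \ref{P:long} apply to $B(o,20)$ once $B(o,K)\Subset\Omega$. On $B(o,K)$ the function $\psi$ lies between two positive constants. For suitable $C_1,C_2$, the function $v:=\ex+\eta(C_1-C_2\psi)$ therefore satisfies
\[
v>\ex\ge0,\qquad\mathcal Lv\le0,\qquad v(o)\le C\eta .
\]
Here we used $\ex(o)\le E\le\eta^2$, which also shows that $o\in\Omega$ when $N\ge A+1$.

\noindent\textbf{STEP 2: Excess estimate.} Let $r_*$ be the supremum of the radii $r\le K$ with $B(o,r)\Subset\Omega$. Join $o$ to a point $y\in B(o,r_*)$ by a shortest path. Fix a small $\varepsilon=\varepsilon(n)$ and put $u_i:=(1-\varepsilon)^i\rho(o,y)$. Let $B_i$ be the ball of radius $\varepsilon u_i$ centred on the path at distance $u_i$ from $y$.

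Then $\varepsilon^{-1}B_i\subseteq B(o,\rho(o,y))\Subset\Omega$ and $B_{i+1}\subseteq2B_i$. By Corollary \ref{C:regular} and Lemma \ref{L:PI}, Theorem \ref{T:harnack} applies to $2B_i$. Together with doubling it gives $\inf_{B_{i+1}}v\le C\inf_{B_i}v$. Since $\ex$ is $1$-Lipschitz,
\[
\ex(y)\le C^{i+1}\eta+2K(1-\varepsilon)^i\qquad\text{for all }i .
\]
Optimizing in $i$ yields $\ex\le C\eta^{c_1}$ on $B(o,r_*)$, with $c_1=c_1(n)\in(0,1]$.

Now take $N:=(2A+2)/c_1$. Then $k\ex\le C\omega^2/k\le\omega^2/2$ on $B(o,r_*)$. Also $F,G\ge L-2K\ge2L/3$ there. Hence $B(o,r_*)\Subset\Omega$, and so the same is true of a slightly larger ball. It follows that $r_*=K$ and $B(o,K)\Subset\Omega$.

\noindent\textbf{STEP 3: Conclusion.} By Proposition \ref{P:long}, the level set $\{f=f(o)-2\}$ is $Ck^{-3}$-accurate on $B(o,20)$. By \eqref{tips}, Proposition \ref{P:diamond} applies with $\xi=1/k$. It gives $\dd_{LGH}(J_1,J_1^X)\le Ck^{-1/2}=C\eta^{1/(2N)}$.
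\end{proof}

\section{The case of timelike sectional curvature bounds}\label{S:sec}

\subsection{From completeness to global hyperbolicity}

Under timelike completeness, maximizers near a line were constructed in \cite{New,GH} by excluding null limit curves. We combine that idea with a maximum principle. The compactness argument in Step 3 is close to one used by Heidenreich--Lange \cite{HL}, who assume global hyperbolicity.

\begin{Proposition}[Diamonds of finite height]\label{P:GH}
Let $\cM$ be future timelike geodesically complete with timelike sectional curvature at least $-k^2$, where $k>0$. If $0<\ell(p,q)<\infty$, then $I(p,q)$ is globally hyperbolic.
\end{Proposition}

\begin{proof}
Constants in this proof may depend on the points involved. Fix $z\in I(p,q)$ and put $u:=\tau(\cdot,z)$. On $P:=\overline{I^-(z)}\cap I^+(p)$ define $u^*(x):=\inf_{x'\ll x}u(x')$. This function is finite, upper semicontinuous and at least $u$.

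Let $\gamma$ be a future causal curve from $x\in I^+(p)$ to $y\in P$, of length $L_{\mathsf g}(\gamma)$. If $x'\ll x$, lower semicontinuity of $\tau$ gives $\tau(x',y')>L_{\mathsf g}(\gamma)$ for some $y'\ll y$. Hence $x\in P$ and
\begin{equation}\label{steep}
u^*(x)\ge L_{\mathsf g}(\gamma)+u^*(y).
\end{equation}
We call $\gamma$ \emph{calibrated} if equality holds.

Suppose further that $\gamma$ is a nonconstant geodesic in a convex neighbourhood, and let $\beta$ be a past timelike geodesic from $x$. By the Gauss lemma, the short geodesic from $\beta_s$ to $y$ has length at least $c\sqrt s$. So for small $s>0$,
\begin{equation}\label{sqrt}
u^*(\beta_s)\ge c\sqrt s+u^*(y).
\end{equation}

\noindent\textbf{STEP 1: Existence of maximizers.} Suppose that $x\in I(p,z)$ and $u^*(\beta_s)\le u^*(x)+Cs$ for small $s>0$. We claim that a timelike geodesic of length $u^*(x)$ joins $x$ to $z$.

First let $a\in P$ satisfy $a\ne z$ or $u^*(a)>0$. Take $a_j\to a$ with $a_j\ll a$, and causal curves from $a_j$ to $z$ whose lengths tend to $u^*(a)$. These curves leave a small coordinate ball about $a$ whose closure lies in a convex neighbourhood. Let $y$ be a limit of their first exit points. By upper semicontinuity and \eqref{steep}, the short causal geodesic from $a$ to $y$ is calibrated.

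For $a=x$ this geodesic is timelike, by \eqref{sqrt}. Extend it to a unit speed geodesic $\sigma:[0,\infty)\to\cM$. By upper semicontinuity there is a largest $l\le u^*(x)$ such that $\sigma|_{[0,l]}$ lies in $P$ and is calibrated. If $\sigma_l\ne z$ or $u^*(\sigma_l)>0$, another calibrated geodesic starts at $\sigma_l$. It makes no corner with $\sigma$, since cutting the corner would violate \eqref{steep}. This contradicts the choice of $l$ and proves the claim. In particular $u(x)=u^*(x)$.

\noindent\textbf{STEP 2: Convexity.} Let $\beta:[0,b]\to I(p,z)$ be a past directed unit speed geodesic. We claim that the upper semicontinuous function $\varphi:=\cosh(ku^*\circ\beta)$ is convex. Otherwise $\varphi$ minus some affine function has a local maximum at an interior point $s_0$. Step 1 applies at $\beta_{s_0}$. By Lemma \ref{L:support} and \eqref{cosh}, $\varphi$ then has a smooth lower support at $s_0$ with positive second derivative, which is a contradiction.

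Thus the difference quotients of $\varphi$ at $0$ are at most $\cosh(k\ell(p,q))/b$, and Step 1 applies at every $x=\beta_0\in I(p,z)$. So $u=u^*$ is continuous on $I(p,z)$, and $z=\exp_xw$ for a future timelike $w$ with $|w|=\ell(x,z)$. Differentiating the support function at $x$ gives
\begin{equation}\label{energy}
k^2\langle w,-\dot\beta_0\rangle\le\cosh(k\ell(p,q))/b .
\end{equation}
The geodesic $\beta$, and hence this bound, can be chosen independently of $z$.

\noindent\textbf{STEP 3: Conclusion.} Let $p\ll x\ll x'\le y\ll q$. The future vectors at $x$ which satisfy \eqref{energy} and $|w|\ge\ell(x,x')$ form a compact set of timelike vectors. Its image under $\exp_x$ contains $J(x',y)$. So $J(x',y)$ has compact closure, and this closure lies in $I(p,q)$.

Suppose that strong causality fails at $x\in I(p,q)$, and choose $z\in I(x,q)$. There are causal curves with both ends tending to $x$ which leave a small coordinate ball. A limit $y$ of their first exit points lies in $P$ and satisfies $u^*(y)\ge u(x)$. Then \eqref{sqrt} contradicts the bound on the difference quotients in Step 2. Finally, a strongly causal spacetime with relatively compact diamonds is globally hyperbolic \cite[Ch.~4]{BEE}.
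\end{proof}

The set $I(p,q)$ is causally convex. In the complete case of Theorem \ref{T:sec} we may therefore replace $\cM$ by $I(p,q)$ and $\Upsilon$ by $\Upsilon|_{[-L/2,L/2]}$, which at most doubles $\eta$. As before, only small $\eta$ matters. From now on $\cM$ is globally hyperbolic, $R=1$, and $k:=1/L+\sqrt\delta\le\eta$. Then \eqref{radial} holds for every $\omega$.

\subsection{The optimal rate}\label{S:rate}

\begin{proof}[Proof of Theorem \ref{T:sec}(i)]
Take $\omega:=C_1\eta$, and let $K$ be the numerical constant required by Propositions \ref{P:short} and \ref{P:diamond}. By \eqref{lip}, $\sqrt{k\ex}\le\sqrt{kE}+CKk\le\omega/2$ on $B(o,20K)$ if $C_1$ is large. For small $\eta$ this ball is thus relatively compact in $\Omega$, and Proposition \ref{P:short} provides accuracy $\zeta=C\eta$.

It remains to improve \eqref{tips}. Write $(F\circ\Upsilon)'=\langle V,\dot\Upsilon\rangle=\cosh\beta$ almost everywhere. Then $\int_{-1}^1(\cosh\beta-1)\le E$, so $\int_{-1}^1\sinh\beta\le C\sqrt E$. Since $|\dot\Upsilon^\perp|\le\sinh(\beta+C\omega)$, inequality \eqref{project} gives $\dd(x_0,x_\pm)\le C\eta$. Now apply Proposition \ref{P:diamond} with $\xi=C\eta$.
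\end{proof}

\subsection{Curvature and dimension of the factor}

\begin{proof}[Proof of Theorem \ref{T:sec}(ii)]
Take any sequence with $\eta_i\to0$. It suffices to find a space $X$ as in the statement such that the diamonds subconverge to $J_1^X$.

Put $\omega_i:=\eta_i^{1/2}$ and $R_i:=\eta_i^{-1/4}$. By \eqref{lip}, the balls $B(o,10R_i)$ are eventually deep. By Proposition \ref{P:short}, the level sets $S_i:=\{f=f(o)-R_i\}$ are $o(1)$-accurate on them. The proof of Proposition \ref{P:diamond} shows that $\dd_{LGH}(J_1,J_1^{S_i})\to0$.

Let $(X,\dd,x_0)$ be an ultralimit of the spaces $(S_i,\pi o)$. It is complete and geodesic. We represent $(t,x)\in\R\times X$, where $x=(x_i)$, by the points $\Phi_{R_i+t}x_i$. Time separations then converge to those of $\R\times X$. All limits below are taken along the ultrafilter.

We will use a hinge inequality, cf.\ \cite{Har,BKR}. Let $v$ be the initial vector of a future or past timelike maximizer $[0,1]\to\cM$ from $m$ to $a$. Let $w$ be timelike, and suppose that $\exp_m(sw)$ stays chronologically related to $a$ for $0\le s<1$. Integrating \eqref{cosh} bounds the time separation $l$ between $a$ and $\exp_mw$ by
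\[
\cosh kl\ge\cosh k|v|\,\cosh k|w|-\frac{\sinh k|v|\,\sinh k|w|}{|v||w|}\,\langle v,w\rangle .
\]
For bounded lengths and $k\to0$, this reads
\begin{equation}\label{hinge}
l^2\ge|v|^2+|w|^2-(2+o(1))\langle v,w\rangle-o(1).
\end{equation}

\noindent\textbf{STEP 1: Curvature.} Let $x,y,z\in X$, and let $x'$ be any midpoint of $x$ and $y$. For large $t$ put
\[
a:=(-3t,z),\qquad b:=(-t,x),\qquad m:=(0,x'),\qquad b':=(t,y).
\]
Let $v,w,w'$ be the initial vectors of maximizers from $m$ to $a,b,b'$. In the limit, $m$ is a midpoint of $b$ and $b'$. By \eqref{hinge}, the hyperbolic angle between $-w$ and $w'$ therefore tends to zero, while $\langle v,w'\rangle$ stays bounded. Hence $\langle v,w+w'\rangle\to0$. Adding \eqref{hinge} for $(v,w)$ and $(v,w')$ gives
\[
\ell(a,b)^2+\ell(a,b')^2\ge2\ell(a,m)^2+2\ell(m,b')^2
\]
in $\R\times X$. The terms in $t$ cancel, and we are left with
\[
\dd(z,x)^2+\dd(z,y)^2\le2\,\dd(z,x')^2+\tfrac12\,\dd(x,y)^2 .
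\]
This is the condition of nonnegative Alexandrov curvature.

\noindent\textbf{STEP 2: Dimension.} For $x\in X$ put $t_x:=(1+\dd(x_0,x)^2)^{1/2}$. Let $v_x$ be the initial vector of a maximizer from $o$ to $(t_x,x)$, so that $|v_x|\to1$. Apply \eqref{hinge} together with a maximizer from $o$ to $(-1,x_0)$. It shows that the direction of $v_x$ lies, in the limit, within $\operatorname{arcosh}t_x$ of a fixed point of the unit hyperboloid $\mathbb H^{n-1}$.

Suppose that $t_x\le t_y$, and let $\alpha$ be the limiting angle between $v_x$ and $v_y$. By \eqref{hinge}, the point $\exp_o(sv_y)$ precedes $(t_x,x)$ for each fixed $s<\exp(-\alpha)$. It also precedes $(t_y,y)$. Its time coordinate tends to $st_y$, by the equality case of the reverse triangle inequality in $\R\times X$. Hence
\[
\dd(x,y)\le t_x+t_y-2\exp(-\alpha)\,t_y\le2t_y\,\alpha .
\]
An $\varepsilon$-separated subset of $B(x_0,r)$ thus has at most $C(n,r)\varepsilon^{1-n}$ points when $\varepsilon\le1$. So $X$ is proper, of dimension at most $n-1$. A subsequence of the length spaces $S_i$ then converges to $X$ in the pointed Gromov--Hausdorff sense, and $\dd_{LGH}(J_1^{S_i},J_1^X)\to0$ along it.
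\end{proof}

\section{Outlook}\label{S:outlook}

Theorem \ref{T:main} and Appendix \ref{A:tidal} show that the tidal threshold for almost-splitting lies between two powers of $1/\eta$. We have not determined the exact power: our $c$ comes from a Harnack constant and is presumably far from optimal. We also do not know whether $\Lambda$ can be dropped in dimension three, where the Schwarzschild example is unavailable. Finally, Theorem \ref{T:sec}(ii) rests on compactness, and it would be of interest to make it effective and independent of the dimension.

\appendix
\section{Sharpness}

\subsection{The dependence on the tidal constant}\label{A:tidal}

In \cite[App.~A]{G6}, the Schwarzschild exterior of mass $m=j^{-6}$ is equipped with a maximizer of half-length $L=j$. Its ends lie at radius $1+o(1)$ and are less than $2j+1$ apart in coordinate time. It is shown there that the distance from $J_4$ to product diamonds does not tend to zero. In this example $\delta=E=0$ and $\eta=4/j$.

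Along a unit speed geodesic, $dt/ds$ is at least the conserved energy. A maximizer from $p$ or to $q$ which lies in $J(p,q)$ and has length at least $L/4$ thus has energy at most $9$ for large $j$. Since it reaches radius $1+o(1)$, its angular momentum is at most $10$. The curvature tensor is $O(mr^{-3})$ in the static frame and is invariant under radial boosts. Planes tangent to such a geodesic therefore have curvature $O(mr^{-3}(1+r^{-2}))=O(m^{-4})$.

Hence $\Lambda\le C\eta^{-24}$. So \eqref{main} fails in dimension four if $1+R\sqrt\Lambda$ is replaced by any function of subpolynomial growth.

\subsection{The rate under sectional curvature bounds}\label{A:rate}

We use that $J_1^X$ is symmetric under $(t,x)\mapsto(-t,x)$, for every metric space $X$. If $\dd_{LGH}(J_1,J_1^X)<\varepsilon$, transferring this symmetry through a correspondence gives a map $z\mapsto z^*$ of $J_1$ with
\[
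|\tau(y^*,x^*)-\tau(x,y)|\le2\varepsilon .
\]
In the examples below, the metrics and diamonds converge to those of a product over a flat torus, and we let $\varepsilon\to0$. As in \cite[App.~A]{G6}, the partners of the tips converge to the tips. In a product diamond with tips $a,b$ one has $4t(z)=\tau(a,z)^2-\tau(z,b)^2$. Hence $t(z^*)=-t(z)+o(1)$, and the time separation between $z$ and $z^*$ is $2|t(z)|+o(1)$. It follows that
\begin{equation}\label{reflect}
(t,x)^*=(-t,x)+o(1)\qquad\text{if $t$ stays away from }0 .
\end{equation}

\noindent\textbf{The deficit.} In the flat cylinder $\R\times(\R/2\mathbb Z)$, let $v>0$ be small and $t_0:=(1+v^2/4)^{1/2}$. Let $\Upsilon$ run straight from $\Upsilon_{-1}=(-t_0,0)$ to $\Upsilon_1=(t_0,v)$, and vertically elsewhere. Then $\delta=0$, $E\le v^2/4$, and $L$ is arbitrary.

The geodesic between the tips with spatial displacement $v-2$ has length $2\sqrt v$. Divide it into three equal parts. If $\varepsilon<\sqrt v/3$, the reflections of the four division points form a chronological chain in $J_1$. By \eqref{reflect}, it extends to a causal curve between the tips with displacement $v+2$. This is impossible, as $v+2>2t_0$. Thus $\dd_{LGH}\ge cE^{1/4}$ for every $X$.

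\medskip
\noindent\textbf{The length and the curvature bound.} For small $\kappa>0$ consider
\[
\mathsf g=dt^2-a(t)^2dx^2-b(t)^2dy^2,\qquad a=1+\kappa t,\quad b=1\quad\text{for }t\ge-2,
\]
where $x$ has period $1$ and $y$ has period $1-\kappa/10$. Let $\Upsilon$ be the $t$-axis, which is maximizing. Since $\int_{-1}^0dt/a\ge1+\kappa/2$, there are two timelike curves from $\Upsilon_{-1}$ to $o$ which circle once in the directions $\pm x$. There are also two from $o$ to $\Upsilon_1$ which circle once in the directions $\pm y$. They can be chosen to gain proper time at a rate of at least $c\sqrt\kappa$.

Sample these curves at time steps of $1/8$, and suppose that $\varepsilon<c\sqrt\kappa/16$. The reflected points again form chronological chains. By \eqref{reflect} they lie near the mirror images of the original points. This also holds for $o^*$, whose position is forced by its neighbours. So there are two causal curves from $\Upsilon_{-1}$ to $o^*$ whose $y$-displacements differ by two periods, and hence $t(o^*)\ge-\kappa/10$. There are also two causal curves from $o^*$ to $\Upsilon_1$ whose $x$-displacements differ by $2$. This contradicts $\int_{-\kappa/10}^1dt/a<1$. Thus $\dd_{LGH}\ge c\sqrt\kappa/16$ for every $X$.

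It remains to extend the metric to the past. Keeping the same formulas on $t>-1/\kappa$ gives a flat example with $\delta=E=0$ and $L=1/(2\kappa)$.

Alternatively, let $a$ be log-concave on $\R$, with $0<a'/a\le2\kappa$ and $a=1+\kappa t$ for $t\ge-4$. Let $b$ be proportional to $a$ for $t\le-3$, and concave and nondecreasing for $t\ge-4$. A timelike plane whose unit normal has orthonormal components $(\nu_0,\nu_1,\nu_2)$, with $\nu_1^2+\nu_2^2-\nu_0^2=1$, has curvature
\[
\nu_0^2\,\frac{a'b'}{ab}-\nu_1^2\,\frac{b''}b-\nu_2^2\,\frac{a''}a\ge-4\kappa^2 .
\]
This example has $\delta=4\kappa^2$, $E=0$ and arbitrary $L$. All three families are globally hyperbolic, so the exponent in Theorem \ref{T:sec}(i) is optimal in each term of \eqref{eta}.

\end{document}
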